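\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}

\title{Randomized linear programming requires polynomially many linear system solves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

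\begin{abstract}
We ask how many linear systems are needed to solve a linear program
\[ \max\{c^\top x : \bA x\ge b\} \]
with $d$ variables and $\mathrm{poly}(d)$ constraints. The matrix $\bA$ is accessed through an exact solver for systems such as $\bA^\top\bW\bA x=h$, where the weights $\bW$ are chosen adaptively and need not be diagonal. We prove that every randomized algorithm needs $\Omega(d^{1/3})$ solves, even to estimate the value of a polynomially conditioned program to constant accuracy. If each system is solved for $q$ right-hand sides at once, then $\Omega((d/q)^{1/3})$ systems are needed. Hence there is no black-box reduction from linear programming to polylogarithmically many linear systems. The best known upper bound is $\tilde O(\sqrt d)$, due to Lee and Sidford. Our proof exploits the fact that solver queries tilt a Gaussian matrix by a product of determinants, each of which is quadratic along rank-one directions.
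\end{abstract}

\section{Introduction}
This paper concerns the linear program
\begin{equation}\label{eq:lp}
\mathrm{OPT}=\max_{x\in\R^d}\{c^\top x:\bA x\ge b\},
\end{equation}
where $\bA\in\R^{n\times d}$, $b\in\R^n$ and $c\in\R^d$. Interior point methods reduce \eqref{eq:lp} to a sequence of linear systems. Up to logarithmic factors, \citet{renegar} uses $\sqrt n$ systems, and the randomized method of \citet{leesidford} uses $\sqrt d$. In practice a few dozen are usually enough. This raises a basic question: can some choice of systems solve every well-conditioned program in polylogarithmically many steps?

We answer this question in the negative for all methods that use the solver as a black box. The algorithm knows $b$ and $c$, but not $\bA$. A \emph{query of width $q$} consists of arbitrary matrices $\bP,\bQ\in\R^{(d+n)\times(d+n)}$ and $\bH\in\R^{(d+n)\times q}$. Its answer is the exact solution $\bZ$ of
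\begin{equation}\label{eq:query}
\bM(\bA)\bZ=\bH,\qquad \bM(\bA):=\bP+\bQ\begin{pmatrix}0&\bA^\top\\ \bA&0\end{pmatrix},
\end{equation}
where $\bM(\bA)$ is required to be nonsingular. For example, the choices
\begin{equation}\label{eq:examples}
\bM(\bA)=\begin{pmatrix}\bI&0\\-\bA&\bI\end{pmatrix}\qquad\text{and}\qquad \bM(\bA)=\begin{pmatrix}\bK&\bA^\top\\-\bW\bA&\bI\end{pmatrix}
\end{equation}
give products $\bA x$ and solves with $\bK+\bA^\top\bW\bA$. Memory and computation between queries are unlimited.

Call \eqref{eq:lp} \emph{well-rounded} if all entries of $\bA,b,c$ lie in $[-3,3]$, and the feasible set contains a ball of radius $d^{-29}$ and lies in the ball of radius $d$ about the origin.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For all integers $k,q\ge1$ and $d\ge Ck^3q$, there are $n\le d^C$, $b$ and $c$ such that every randomized algorithm that makes $k$ queries of width $q$ fails, with probability more than $2/5$, to estimate $\mathrm{OPT}$ within $1/4$ on some well-rounded program $(\bA,b,c)$. This remains true if the algorithm may also compute $d^{10}$ adaptively chosen products $\bA^\top y$ for free.
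\end{theorem}

For $q=1$ this is a lower bound of $\Omega(d^{1/3})$ solves. To our knowledge, no published lower bound in this model exceeds a polylogarithm. The dependence on $q$ also identifies when few systems can suffice. One query of width $d$ reveals $\bA$, whereas any method with polylogarithmically many queries needs width $d/\log^{O(1)}d$.

The theorem leaves a gap between $d^{1/3}$ and $\sqrt d$. It is also a statement about oracle access, and it does not bound the running time of algorithms that read all of $\bA$. In our instances $n$ is a large power of $d$, which we have not tried to reduce.

\subsection{Related work}
Earlier iteration lower bounds concern particular families of interior point methods. \citet{toddye} treat long-step primal-dual methods, and \citet{deza} use redundant constraints to bend the logarithmic central path. \citet{abgj} and \citet{agv} show that path-following methods are not strongly polynomial, using programs with very large coefficients. These results assume that the iterates stay near a central path, while Theorem~\ref{thm:main} assumes nothing about the iterates.

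On the algorithmic side, \citet{jkz} recently solved linear programs with logarithmically many matrix inversions. Their recentering step works with the entries of a full projection matrix, so their result is consistent with ours.

Information-theoretic lower bounds are known for the weaker matrix-vector oracle. They cover eigenvectors and linear systems \citep{ser,bhsw,dem}, matrix games \citep{ks,wufang}, and packing and covering programs \citep{dk}. Several of the randomized bounds use the fact that the unexplored block of a Gaussian matrix remains Gaussian. That fact fails for a solver, whose answers carry a Jacobian factor of the kind found in the Kac--Rice formula \citep{aw}. Controlling this factor is our main technical task.

We also use several known ideas. Our instance encodes pointer chasing \citep{nw}, and round lower bounds of this type have been applied to streaming linear programming \citep{akz}. The counting step in Lemma~\ref{lem:mask} follows the analysis of uniform sampling by \citet{clmmps}. Lemma~\ref{lem:tilt} is an anti-concentration bound in the spirit of \citet{cw}, which we prove with the rotation argument of Maurey and Pisier \citep{pisier}.

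\section{Setup}
We write $\norm{\cdot}$ for the Euclidean and operator norms, $\norm{\cdot}_F$ for the Frobenius norm, and $\Pi_S$ for the orthogonal projector onto a subspace $S$. The density of an array of independent $\mathcal N(0,s^2)$ variables is $\phi_s$. Algorithms are Borel measurable, and an algorithm that makes a singular query fails. By padding, we assume that exactly $k$ queries are made, with exactly $d^{10}$ free products before each query and after the last one.

Our parameters are
\begin{gather*}
T=2k+1,\quad m=d^2,\quad R=\lceil9\log_2d\rceil,\quad \eta=d^{-9},\quad \eps=d^{-28},\quad \nu=d^{-30},\quad\theta=d^{-50},\\
N=d^{C_1},\qquad \beta^2=\frac1{4(C_1+6)\ln d},\qquad \rho^2=\frac1{400(C_1+6)}.
\end{gather*}
The integer $C_1\ge25$ is an absolute constant fixed in Lemma~\ref{lem:shift}. Exponents written as $d^{O(1)}$ never depend on $C_1$. The constant $C$ is chosen last, so we may assume that $d$ is large. All $o(1)$ terms are uniform in $k$ and $q$.

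Let $B$ be the largest even integer that is at most $d/T$. For large $C$ we have
\begin{equation}\label{eq:B}
B\ge400\,kqT/\rho^2.
\end{equation}
Split $[d]$ into \emph{layers} $V_1,\dots,V_T$ of size $B$ and a remainder $V_0$. Fix $u_1\in V_1$, and let $c$ be the indicator vector of a fixed half of $V_T$. Let $\pi$ consist of independent uniform bijections $V_t\to V_{t+1}$ for $1\le t<T$. It defines a path $u_{t+1}=\pi(u_t)$ and a bit $\chi=c_{u_T}$.

\subsection{Properties of the hard instance}
We first build a system $\bA_0x\ge b$. It begins with the constraints
\[ x_u\ge-\eps\quad(u\in[d]),\qquad -\sum_{u\in V_t}x_u\ge-1-\eps\quad(0\le t\le T),\qquad x_{u_1}\ge1-\eps. \]
Let $u\in V_t$ with $1\le t<T$. A \emph{sample} for $u$ contains each element of $V_t\setminus\{u\}$ independently with probability $1/T$. A \emph{mask} for $u$ is a vector supported on the union of $R$ independent samples, with independent $\mathcal N(1,\beta^2)$ entries there. For $v\in V_{t+1}$, let $\mu_{uv}$ be the law of $e_v$ plus a mask for $u$.

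For every such pair $(u,v)$ we add $m$ \emph{groups} with \emph{tail} $u$. Each group has $N$ independent rows drawn from $\mu_{uv}$, all with right-hand side $-\eps$. To \emph{mark} a group means to subtract $e_u$ from one of its rows, chosen uniformly. We mark exactly the groups with $v=\pi(u)$. A marked row therefore reads
\[ x_{\pi(u)}+\inner{\text{mask},x}\ge x_u-\eps. \]
Finally, we set
\[ \bA=\bA_0+\nu\bG, \]
where $\bG$ is an independent standard Gaussian matrix. Note that $n\le d^5N$, and that $b$ and $c$ are not random. The marked rows push a unit of mass along the path, which gives the following lemma.

\begin{lemma}\label{lem:value}
With probability $1-o(1)$, the program is well-rounded and $|\mathrm{OPT}-\chi|\le1/8$.
\end{lemma}

The purpose of the masks is to disguise the marking from an observer who sees each row only on a subspace $S\subseteq\R^d$. Say that $K\subseteq V_t\setminus\{u\}$ \emph{covers} $u$ if some vector $z$ supported on $K$ satisfies $\norm z\le\rho$ and $z-e_u\in S^\perp$. The \emph{exposed set} $E(S)$ consists of those $u\in V_1\cup\dots\cup V_{T-1}$ that a sample covers with probability less than $1/2$. Clearly $E(\{0\})=\emptyset$, and $E(S)$ grows with $S$.

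\begin{lemma}\label{lem:mask}
Let $\dim S\le kq$. Then $|E(S)\cap V_t|\le B/100$ for all $t$. Moreover, for every pair $(u,v)$ with $u\notin E(S)$, there are measurable maps $\ell:\R^d\to[0,d]$ and $\delta:\R^d\to S^\perp$ with $\norm{\delta(a)}\le2$ and $\int\ell\,d\mu_{uv}\ge1-d^{-8}$, such that for all measurable $\Phi\ge0$,
\begin{equation}\label{eq:mask}
\int\Phi(a-e_u)\,d\mu_{uv}(a)\ge\int\ell(a)\,\Phi(a+\delta(a))\,d\mu_{uv}(a).
\end{equation}
\end{lemma}

\subsection{Properties of determinants and tilted Gaussians}
\begin{lemma}\label{lem:degree}
For fixed $\bH$ and $\bC$, possibly empty, the polynomial
\[ \bA\mapsto\det\begin{pmatrix}\bM(\bA)&\bH\\ \bC&0\end{pmatrix} \]
has degree at most $2d$. It has degree at most $2$ on every line whose direction has rank one.
\end{lemma}
\begin{proof}
Replacing $\bA$ by $\bA+s\Delta$ adds $s$ times a matrix of rank at most $2\,\mathrm{rank}(\Delta)$. That rank bounds the degree of the determinant in $s$.
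\end{proof}

In the next lemma, it is essential that the derivative bound does not depend on the dimension.

\begin{lemma}\label{lem:tilt}
Let $D\ge1$, let $F\ne0$ be a polynomial on $\R^M$ of degree at most $D$, and let $g$ have density proportional to $|F|\phi_1$. Then
\begin{equation}\label{eq:tiltnorm}
\E\norm g^2\ge M-(2D+2)\sqrt M.
\end{equation}
Moreover, for every vector-valued polynomial $w$ of degree at most $D$ and every $\alpha\in(0,1)$, with probability at least $1-\alpha$,
\begin{equation}\label{eq:tiltder}
\norm{\nabla w(g)}_F+\norm{\nabla^2w(g)}_F\le O(D^6/\alpha^2)\,\norm{w(g)}.
\end{equation}
\end{lemma}

Lemmas~\ref{lem:value}, \ref{lem:mask} and \ref{lem:tilt} are proved in the appendix.

\section{Hiding a path from the solver}
The argument has three steps. We first add arbitrarily small noise to the queries, which gives the answers an explicit density. We then summarize the subspaces on which the algorithm has seen the rows, and show that marking a group barely affects this summary until its tail has been exposed. Finally, we deduce that $\pi$ remains nearly uniform outside the exposed set.

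\subsection{A noisy oracle}
The \emph{$\sigma$-noisy oracle} answers a query by $\bM(\bA)^{-1}(\bH+\sigma\Xi)$ and a free product by $\bA^\top y+\sigma\xi$, where $\Xi$ and $\xi$ are fresh standard Gaussians.

\begin{lemma}\label{lem:noise}
Suppose that, on the hard instance, a deterministic algorithm with the exact oracle estimates $\chi$ within $3/8$ with probability greater than $p$. Then for some $\sigma>0$, a deterministic algorithm with the $\sigma$-noisy oracle outputs $\chi$ with probability greater than $p$. Furthermore, $\det\bM(\cdot)$ is a nonzero polynomial for each of its queries.
\end{lemma}
\begin{proof}
The algorithm consists of finitely many Borel maps, which send the past answers to the next request or to the output. By the theorems of Lusin and Tietze, we can replace them by continuous maps while changing the exact run with arbitrarily small probability. Fix a matrix $\bA$ on which the new algorithm succeeds, and fix the Gaussian noise. All queries of the exact run are nonsingular, so the noisy run converges to the exact run as $\sigma\to0$. By Fatou's lemma, thresholding the output at $1/2$ gives $\chi$ with probability greater than $p$ for some $\sigma>0$. Lastly, replace each query whose determinant vanishes identically by $(\bI,0,0)$. This does not affect successful runs.
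\end{proof}

We fix such an algorithm for the rest of this section. None of our estimates depends on $\sigma$. A \emph{configuration} $\Ccal$ is any set of marked groups, and $\Pr_\Ccal$ refers to a run on the corresponding random matrix. Given $\bA_0$, the matrix $\bA$ and the answers have a joint density. Hence, under every configuration, all queries are almost surely nonsingular.

Write each column of an answer as $(x,y)\in\R^d\times\R^n$, and let $X_j$ be the span of the $x$-parts of the first $j$ answers. Almost surely $\dim X_j=jq$.

Fix $1\le j\le k+1$, and let $\tau$ be the history before query $j$, or the whole history if $j=k+1$. Put $X=X_{j-1}$. Let $Y$ be the span of the $y$-parts of the answers in $\tau$ and of the vectors used in its free products, so that $\dim Y\le d^{11}$. Let $f_i=\det\bM_i$ be the determinant of query $i$. The density of $\tau$ given $\bA$ is
\[ p(\tau\mid\bA)=\prod_{i<j}|f_i(\bA)|^q\,\phi_\sigma\bigl(\bM_i(\bA)\bZ_i-\bH_i\bigr)\prod_{(y,h)}\phi_\sigma(h-\bA^\top y), \]
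where $(y,h)$ ranges over the free products and their answers. The Gaussian factors depend on $\bA$ only through $\bA\Pi_X$ and $\Pi_Y\bA$. Thus, whenever $p(\tau\mid\bA)>0$,
\begin{equation}\label{eq:ratio}
\frac{p(\tau\mid\bA+\Delta)}{p(\tau\mid\bA)}=\prod_{i<j}\left|\frac{f_i(\bA+\Delta)}{f_i(\bA)}\right|^q\qquad\text{for all }\Delta\in\Fcal:=\{\Delta:\Delta\Pi_X=0,\ \Pi_Y\Delta=0\}.
\end{equation}

\subsection{Marking a single row}
We now define the summary. For $i\le k$, let $\Pi_i$ be the projector onto $X_i\cap X_{i-1}^\perp$. Obtain $\tilde\Pi_i$ by replacing each entry $s$ of $\Pi_i$ with $\theta\lfloor s/\theta+U\rfloor$, using an independent uniform $U\in[0,1)$ each time. Set
\[ \omega_i=(\tilde\Pi_1,\dots,\tilde\Pi_i)\quad(0\le i\le k),\qquad \omega_{k+1}=(\omega_k,\text{output bit}). \]
Each $\omega_i$ takes at most $e^{d^4}$ values. By a fixed rule, choose a rank-$q$ orthogonal projector nearest to $\tilde\Pi_i$ in Frobenius norm. It lies within $2d\theta$ of $\Pi_i$. Let $S_i$ be the sum of the ranges of the first $i$ chosen projectors, and let $E_i=E(S_i)$. These objects are determined by $\omega_i$. We have $\dim S_i\le kq$, $\emptyset=E_0\subseteq\dots\subseteq E_k$, and
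\begin{equation}\label{eq:round}
\norm{\Pi_{X_i}\delta}\le d^2\theta\norm\delta\qquad\text{for all }\delta\in S_i^\perp.
\end{equation}

The next lemma says that a change orthogonal to $S_{j-1}$ in a random row is close to a change in $\Fcal$, and that the latter is almost invisible. Part (iii) prevents the next solve from steering its answer toward the changed row.

\begin{lemma}\label{lem:shift}
The following holds if $C_1$ is large enough. Fix a configuration, a group and $j\le k+1$. For each row $r$ of the group, let $\delta_r\in S_{j-1}^\perp$ be a function of $(\bA_0,\omega_{j-1})$ with $\norm{\delta_r}\le2$, and put
\[ \Delta_r=\Pi_{Y^\perp}e_r\delta_r^\top\Pi_{X^\perp},\qquad\Lambda_r=e_r\delta_r^\top-\Delta_r. \]
With probability $1-O(\eta)$ over the run and an independent uniform row $r$ of the group:
\begin{enumerate}
\item[(i)] $|\inner{\bG,\Lambda_r}|/\nu+\norm{\Lambda_r}_F^2/\nu^2\le\eta$;
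\item[(ii)] $p(\tau\mid\bA+\Delta_r)\ge(1-\eta)\,p(\tau\mid\bA)$;
\item[(iii)] if $j\le k$, then answering query $j$ with $\bA+\Delta_r$ in place of $\bA$, and with the same noise, gives a rank-$q$ projector within $\eta\theta/d^2$ of $\Pi_j$ in operator norm.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g=\Pi_{Y^\perp}\bG\Pi_{X^\perp}$ be the projection of $\bG$ onto $\Fcal$. Condition on $\bA_0$, $\tau$, $\bG-g$ and the noise $\Xi$ of query $j$. By \eqref{eq:ratio}, the conditional density of $g$ on $\Fcal$ is proportional to $|F|\phi_1$, where $F=\prod_{i<j}f_i^q$ is viewed as a polynomial in $g$. By Lemma~\ref{lem:degree}, we may therefore apply Lemma~\ref{lem:tilt} with $D=2d^2$ and $M=(n-\dim Y)(d-\dim X)$.

\emph{Part (i).} We have $\norm{\bG\Pi_{X^\perp}}_F^2\le n(d-\dim X)+\sqrt d\,\norm{\bG^\top\bG-n\bI}_F$. Unconditionally $\bG$ is standard Gaussian, so $\E\norm{\bG^\top\bG-n\bI}_F\le2d\sqrt n$. Together with \eqref{eq:tiltnorm}, this gives
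\begin{equation}\label{eq:YG}
\begin{split}
\E\norm{\Pi_Y\bG\Pi_{X^\perp}}_F^2&=\E\norm{\bG\Pi_{X^\perp}}_F^2-\E\norm g_F^2\\
&\le d^{12}+2d^{3/2}\sqrt n+(2D+2)\sqrt{nd}\le d^{O(1)}\sqrt N.
\end{split}
\end{equation}
Since $\Lambda_r=\Pi_Ye_r\delta_r^\top\Pi_{X^\perp}+e_r\delta_r^\top\Pi_X$, inequality \eqref{eq:round} yields
\[ |\inner{\bG,\Lambda_r}|\le2\norm{e_r^\top\Pi_Y\bG\Pi_{X^\perp}}+2d^2\theta\norm{e_r^\top\bG},\qquad\norm{\Lambda_r}_F\le2\norm{\Pi_Ye_r}+2d^2\theta. \]
The three norms on the right have second moments at most $d^{O(1)}N^{-1/2}$, $d$ and $d^{11}/N$, respectively, where the first bound comes from \eqref{eq:YG}. By Markov's inequality, with probability at least $1-3\eta$ the quantity in (i) is at most $d^{O(1)}N^{-1/4}+O(d^{-13})$. This is at most $\eta$ for large $C_1$.

\emph{Parts (ii) and (iii).} Let $w$ be a vector of determinants of the form in Lemma~\ref{lem:degree}, determined by $\tau$ and $\Xi$. Since $\Delta_r\in\Fcal$ has rank at most one, the second-order Taylor expansion is exact:
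\[ w(\bA+\Delta_r)-w(\bA)=\frac1\nu\nabla w[\Delta_r]+\frac1{2\nu^2}\nabla^2w[\Delta_r,\Delta_r], \]
where the derivatives are taken in $g\in\Fcal$. The matrices $\Delta_r$ are the projections onto $\Fcal$ of the matrices $e_r\delta_r^\top$, which are pairwise orthogonal and have Frobenius norm at most $2$. The tensor squares of the latter are also pairwise orthogonal. Hence Bessel's inequality gives
\[ \sum_r\norm{\nabla w[\Delta_r]}^2\le4\norm{\nabla w}_F^2,\qquad\sum_r\norm{\nabla^2w[\Delta_r,\Delta_r]}^2\le16\norm{\nabla^2w}_F^2. \]
Apply \eqref{eq:tiltder} with $\alpha=\eta/d$, and then Markov's inequality over $r$. With probability at least $1-2\eta/d$,
\begin{equation}\label{eq:stable}
\norm{w(\bA+\Delta_r)-w(\bA)}\le\kappa\norm{w(\bA)},\qquad\kappa=d^{O(1)}N^{-1/2}.
\end{equation}

We use \eqref{eq:stable} for each $f_i$ with $i\le\min\{j,k\}$. The ratio in \eqref{eq:ratio} is then at least $(1-\kappa)^{kq}\ge1-d\kappa$, which proves (ii) for large $C_1$. It also follows that query $j$ is nonsingular at $\bA+\Delta_r$.

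For (iii), let $\bC=(\Pi_{X^\perp}\ \ 0)\in\R^{d\times(d+n)}$. We use \eqref{eq:stable} once more, for the vector with entries
\[ w_I(\bA)=\det\begin{pmatrix}\bM_j(\bA)&\bH_j+\sigma\Xi\\ \bC_I&0\end{pmatrix}=(-1)^qf_j(\bA)\det(\bC_I\bZ_j), \]
where $I$ ranges over the sets of $q$ rows of $\bC$. The columns of $\bC\bZ_j$ span the range of $\Pi_j$, so $w(\bA)$ is a Pl\"ucker vector of that subspace. By \eqref{eq:stable}, $w(\bA+\Delta_r)$ is nonzero, and the sine of its angle with $w(\bA)$ is at most $\kappa$. By the Cauchy--Binet formula, the cosine of this angle is the product of the cosines of the principal angles between the two subspaces. Thus every principal angle has sine at most $\kappa$, and the two projectors differ by at most $\kappa$. This proves (iii) for large $C_1$. A union bound over the at most $k+1$ uses of \eqref{eq:stable} completes the proof.
\end{proof}

\begin{theorem}\label{thm:onerow}
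Let $\Ccal'$ be obtained from $\Ccal$ by marking one more group, with tail $u$. Then for every $1\le j\le k+1$,
\[ \sum_{\omega\,:\,u\notin E_{j-1}(\omega)}\bigl|\Pr\nolimits_\Ccal[\omega_j=\omega]-\Pr\nolimits_{\Ccal'}[\omega_j=\omega]\bigr|=O(d^{-7}). \]
\end{theorem}
\begin{proof}
Let $\Omega$ be any set of values of $\omega_j$ on which $u\notin E_{j-1}$. We first show that
\begin{equation}\label{eq:oneside}
\Pr\nolimits_{\Ccal'}[\omega_j\in\Omega]\ge\Pr\nolimits_\Ccal[\omega_j\in\Omega]-O(d^{-8}).
\end{equation}
For fixed $\tau$, $\omega_{j-1}$ and $\Xi$, let $\psi(\bA)$ be the probability over the last rounding that $\omega_j\in\Omega$. We set $\psi(\bA)=0$ if query $j$ is singular or its projector has rank less than $q$. For $j=k+1$, the value $\psi$ is an indicator that does not depend on $\bA$. Define
\[ \Phi(\bA_0)=\int\phi_\nu(\bA-\bA_0)\,p(\tau\mid\bA)\,\E_\Xi\psi(\bA)\,d\bA. \]
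Draw $\bA_0$ according to $\Ccal$, and let $r$ be a uniform row of the new group. Then
\[ \Pr\nolimits_{\Ccal'}[\omega_j\in\Omega]=\int\sum_{\omega_{j-1}}\Pr[\omega_{j-1}\mid\tau]\;\E_{\bA_0,r}\,\Phi(\bA_0-e_re_u^\top)\,d\tau. \]
Under $\Ccal$, the rows $a_r$ of this group in $\bA_0$ are independent with law $\mu_{uv}$. For each $\omega_{j-1}$ with $u\notin E_{j-1}$, take $\ell$ and $\delta$ from Lemma~\ref{lem:mask} with $S=S_{j-1}$. For the other values $\psi=0$, and we take $\ell=1$ and $\delta=0$. Put $\delta_r=\delta(a_r)$. By \eqref{eq:mask},
\[ \E_{\bA_0,r}\,\Phi(\bA_0-e_re_u^\top)\ge\E_{\bA_0,r}\,\ell(a_r)\,\Phi(\bA_0+e_r\delta_r^\top). \]
In the integral defining the last $\Phi$, the matrix $\Delta_r$ is a constant, so we may translate $\bA$ by $\Delta_r$. This gives
\[ \Pr\nolimits_{\Ccal'}[\omega_j\in\Omega]\ge\E_{\Ccal,r}\left[\ell(a_r)\exp\Bigl(\frac{\inner{\bG,\Lambda_r}}\nu-\frac{\norm{\Lambda_r}_F^2}{2\nu^2}\Bigr)\frac{p(\tau\mid\bA+\Delta_r)}{p(\tau\mid\bA)}\,\psi(\bA+\Delta_r)\right]. \]
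Changing an entry by $s$ changes the law of its rounding by at most $|s|/\theta$ in total variation. So on the event of Lemma~\ref{lem:shift} we have $\psi(\bA+\Delta_r)\ge\psi(\bA)-\eta$, and the product of the last three factors is at least $\psi(\bA)-3\eta$. Since $0\le\ell\le d$,
\[ \Pr\nolimits_{\Ccal'}[\omega_j\in\Omega]\ge\E_\Ccal\Bigl[\psi(\bA)\cdot\frac1N\sum_r\ell(a_r)\Bigr]-O(d\eta). \]
For each fixed value of $\omega_{j-1}$, Hoeffding's inequality shows that $\frac1N\sum_r\ell(a_r)\ge1-d^{-8}-\eta$, except with probability $\exp(-2N/d^{20})$. A union bound over the at most $e^{d^4}$ values proves \eqref{eq:oneside}.

Now stop the summary at the first $i\le k$ with $u\in E_i$, or at $i=k+1$ if there is none. Every stopped summary of length $i$ has $u\notin E_{i-1}$. Summing \eqref{eq:oneside} over the $k+1$ lengths shows that the two laws of the stopped summary are within $O(d^{-7})$ in total variation. The events in the theorem are disjoint and are determined by the stopped summary, so the claim follows.
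\end{proof}

\subsection{Uniformity outside the exposed set}
We return to the hard instance, in which the configuration is given by the random $\pi$.

\begin{lemma}\label{lem:uniform}
For each $1\le j\le k+1$, the law of $(\pi,\omega_j)$ is within $O(d^{-3})$ in total variation of a law $\mathcal Q_j$ with the same $\omega_j$-marginal and the following property. Under $\mathcal Q_j$, given $\omega_j$ and the restriction of $\pi$ to $E_{j-1}$, the map $\pi$ is uniform among the extensions of that restriction.
\end{lemma}
\begin{proof}
Let $p_\pi(\omega)=\Pr[\omega_j=\omega\mid\pi]$. For fixed $\omega$, let $\Gamma$ be the group of permutations of $V_1\cup\dots\cup V_{T-1}$ that preserve each layer and fix $E_{j-1}$ pointwise. Let $\mathcal Q_j$ give $(\pi,\omega)$ the mass $\Pr[\pi]\cdot\E_{\gamma\in\Gamma}\,p_{\pi\circ\gamma}(\omega)$. This law has the stated marginal and conditional distributions.

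Every $\gamma\in\Gamma$ is a product of distinct transpositions in $\Gamma$. Since $\pi$ is uniform, the triangle inequality gives
\[ \E_\pi|p_\pi(\omega)-p_{\pi\circ\gamma}(\omega)|\le\sum_{(u\,u')\in\Gamma}\E_\pi|p_\pi(\omega)-p_{\pi\circ(u\,u')}(\omega)|. \]
Average over $\gamma$ and sum over $\omega$. A fixed pair $u,u'$ appears only for those $\omega$ with $u,u'\notin E_{j-1}$. The configurations of $\pi$ and $\pi\circ(u\,u')$ differ in $4m$ groups, each with tail $u$ or $u'$. By Theorem~\ref{thm:onerow}, the pair contributes $O(md^{-7})=O(d^{-5})$. There are at most $d^2$ pairs.
\end{proof}

\section{Main results}
It remains to show that $k$ rounds of exposure are unlikely to uncover a path of length $2k$.

\begin{theorem}\label{thm:noisy}
For every $\sigma>0$, an algorithm of the kind produced by Lemma~\ref{lem:noise} outputs $\chi$ with probability at most $52/99+o(1)$.
\end{theorem}
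\begin{proof}
Work under $\mathcal Q_j$, and condition on $\omega_j$ and on the restriction of $\pi$ to $E_{j-1}$. These data determine whether there is an $s<t$ with $u_s\notin E_{j-1}$. If there is, they also determine the first such $s$ and the vertex $u_s$. Then $\pi(u_s)$ is uniform on at least $0.99B$ vertices and is independent of the later bijections. Since those maps are injective,
\begin{equation}\label{eq:spread}
\text{each value of $u_t$ has conditional probability at most }\frac1{0.99B}.
\end{equation}

Call $t\le2k$ \emph{early} if, for some $j\le k$, we have $u_t\in E_j\setminus E_{j-1}$ while $u_s\notin E_{j-1}$ for some $s<t$. The set $E_j$ is determined by $\omega_j$. So \eqref{eq:spread} and Lemmas~\ref{lem:uniform} and \ref{lem:mask} give
\[ \Pr[t\text{ is early}]\le\sum_{j=1}^k\left(\frac{\E|(E_j\setminus E_{j-1})\cap V_t|}{0.99B}+O(d^{-3})\right)\le\frac1{99}+o(1). \]

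Suppose that $u_1,\dots,u_{2k}$ all lie in $E_k$. If $t$ is not early, then $u_t$ is exposed strictly later than all its predecessors. Hence at most $k$ indices are not early, and at least $k$ are early. By Markov's inequality, this has probability at most $2/99+o(1)$.

Otherwise, some $u_s$ with $s<T$ lies outside $E_k$. The output bit is part of $\omega_{k+1}$, and it is correct for exactly $B/2$ values of $u_T$. By \eqref{eq:spread} with $j=k+1$ and $t=T$, this case occurs together with a correct output with probability at most $50/99+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose an algorithm succeeds with probability at least $3/5$ on every well-rounded program with our $n$, $b$ and $c$. By Lemma~\ref{lem:value}, we can fix its random seed so that, on the hard instance, it estimates $\chi$ within $3/8$ with probability greater than $0.59$. Lemma~\ref{lem:noise} then contradicts Theorem~\ref{thm:noisy} once $C$, and hence $d$, is large. Finally, $n\le d^{C_1+5}\le d^C$.
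\end{proof}

The theorem applies to methods that reweight the constraints by leverage scores, as \citet{leesidford} do. It still applies if they are also given an accurate copy of each Hessian.

\begin{corollary}
Suppose a randomized method accesses $\bA$ only as follows. In each iteration it chooses a positive diagonal $\bW$ and vectors $h,y$, and it receives
\begin{enumerate}
\item[(a)] the vectors $x=(\bA^\top\bW\bA)^{-1}(h+\bA^\top y)$ and $\bA x$;
\item[(b)] some factor-$2$ approximations of all leverage scores of $\bW^{1/2}\bA$;
\item[(c)] some $(1\pm d^{-3})$ spectral approximation of $\bA^\top\bW\bA$.
\end{enumerate}
If, for all valid approximations, it estimates $\mathrm{OPT}$ within $1/4$ with probability $2/3$ on all well-rounded programs with $n\le d^C$, then it needs $\Omega((d/\log d)^{1/3})$ iterations.
\end{corollary}
\begin{proof}
The matrix $\bA$ has full column rank because the feasible set is nonempty and bounded. Use the second matrix in \eqref{eq:examples} with $\bK=0$. One right-hand side gives (a). Another $O(\log d)$ right-hand sides apply the projector onto the range of $\bW^{1/2}\bA$ to Gaussian vectors, which gives (b) by the Johnson--Lindenstrauss lemma. The empirical covariance of $d^9$ free products $\bA^\top\bW^{1/2}\xi$, with $\xi$ standard Gaussian, gives (c). Over at most $d$ iterations, these simulations fail with probability $o(1)$. Now apply Theorem~\ref{thm:main} with $q=O(\log d)$.
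\end{proof}

\section{Conclusion}
We have shown that black-box reductions from linear programming to linear systems need polynomially many solves, even with randomization, exact arithmetic and arbitrary weights. The optimal exponent of $d$ lies between $1/3$ and $1/2$, and determining it remains open. Our proof relies on having many more constraints than variables, so it would also be interesting to obtain a comparable randomized bound when $n=O(d)$.

\begin{thebibliography}{99}
\bibitem[Allamigeon et~al.(2018)]{abgj} X.~Allamigeon, P.~Benchimol, S.~Gaubert, and M.~Joswig. Log-barrier interior point methods are not strongly polynomial. \emph{SIAM J. Appl. Algebra Geom.}, 2018.
\bibitem[Allamigeon et~al.(2022)]{agv} X.~Allamigeon, S.~Gaubert, and N.~Vandame. No self-concordant barrier interior point method is strongly polynomial. In \emph{STOC}, 2022.
\bibitem[Assadi et~al.(2019)]{akz} S.~Assadi, N.~Karpov, and Q.~Zhang. Distributed and streaming linear programming in low dimensions. In \emph{PODS}, 2019.
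\bibitem[Aza\"is and Wschebor(2009)]{aw} J.-M.~Aza\"is and M.~Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem[Braverman et~al.(2020)]{bhsw} M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth. The gradient complexity of linear regression. In \emph{COLT}, 2020.
\bibitem[Carbery and Wright(2001)]{cw} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.}, 2001.
\bibitem[Cohen et~al.(2015)]{clmmps} M.~B.~Cohen, Y.~T.~Lee, C.~Musco, C.~Musco, R.~Peng, and A.~Sidford. Uniform sampling for matrix approximation. In \emph{ITCS}, 2015.
\bibitem[Derezi\'nski et~al.(2026)]{dem} M.~Derezi\'nski, E.~N.~Epperly, and R.~A.~Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.
\bibitem[Deza et~al.(2008)]{deza} A.~Deza, E.~Nematollahi, and T.~Terlaky. How good are interior point methods? Klee--Minty cubes tighten iteration-complexity bounds. \emph{Math. Program.}, 2008.
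\bibitem[Diakonikolas and Kornowski(2026)]{dk} J.~Diakonikolas and G.~Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.
\bibitem[Janson(1997)]{janson} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem[Jiang et~al.(2026)]{jkz} S.~Jiang, R.~Kyng, and G.~Z\"ocklein. Solving linear programs in truly matrix multiplication time. arXiv:2612.24403, 2026.
\bibitem[Kornowski and Shamir(2025)]{ks} G.~Kornowski and O.~Shamir. The oracle complexity of simplex-based matrix games: Linear separability and Nash equilibria. In \emph{COLT}, 2025.
\bibitem[Lee and Sidford(2019)]{leesidford} Y.~T.~Lee and A.~Sidford. Solving linear programs with $\tilde O(\sqrt{\mathrm{rank}})$ linear system solves. arXiv:1910.08033, 2019.
\bibitem[Nisan and Wigderson(1993)]{nw} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.}, 1993.
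\bibitem[Pisier(1986)]{pisier} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, 1986.
\bibitem[Renegar(1988)]{renegar} J.~Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. \emph{Math. Program.}, 1988.
\bibitem[Simchowitz et~al.(2018)]{ser} M.~Simchowitz, A.~El~Alaoui, and B.~Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. In \emph{STOC}, 2018.
\bibitem[Todd and Ye(1996)]{toddye} M.~J.~Todd and Y.~Ye. A lower bound on the number of iterations of long-step primal-dual linear programming algorithms. \emph{Ann. Oper. Res.}, 1996.
\bibitem[Wu and Fang(2026)]{wufang} W.~Wu and C.~Fang. Randomized matvec lower bounds for simplex-based matrix games. arXiv:2610.02095, 2026.
\end{thebibliography}

\appendix
\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:value}}
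\begin{proof}
For $t<T$, let $\bar a_t$ be the average of the masks of the $m$ marked rows with tail $u_t$. We claim that, with probability $1-o(1)$:
\begin{enumerate}
\item[(a)] all mask entries lie in $[0,2]$;
\item[(b)] all entries of $\bG$ lie in $[-d,d]$;
\item[(c)] all entries of every $\bar a_t$ are at most $2R/T$.
\end{enumerate}
Properties (a) and (b) follow from Gaussian tail bounds, since $nd\le d^{C_1+6}$. For (c), a mask entry has mean at most $R/T$ and second moment at most $2R/T$. By Chebyshev's inequality, an entry of $\bar a_t$ exceeds $2R/T$ with probability at most $2T/m$. At most $d$ entries are involved in total, and $2Td/m=o(1)$. We assume (a)--(c) from now on. In particular, all entries of $\bA$ lie in $[-3,3]$.

Let $x^\circ=\sum_{t=1}^Te_{u_t}$. The masks are nonnegative and $x^\circ_{\pi(u)}=x^\circ_u$, so $x^\circ$ has slack at least $\eps$ in every row of $\bA_0x\ge b$. By (b),
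\begin{equation}\label{eq:perturb}
\norm{(\bA-\bA_0)x}_\infty\le\eps\norm x_1/d\qquad\text{for all }x.
\end{equation}
Hence $x^\circ$ has slack at least $\eps/2$ in $\bA x\ge b$. The rows have norm at most $3\sqrt d$, so the ball of radius $d^{-29}$ about $x^\circ$ is feasible.

Now let $x$ be any feasible point. By \eqref{eq:perturb}, it satisfies the unperturbed constraints with $\eps$ replaced by $\eps'=\eps(1+\norm x_1/d)$. These constraints give $\norm x_1\le(T+1)(1+\eps')+2d\eps'$, which implies $\norm x_1\le d$. Thus the program is well-rounded, and $\eps'\le2\eps$.

Put $s_t=1-x_{u_t}+2d\eps$. The lower bounds on the coordinates and the upper bound on their sum give
\[ \sum_{v\in V_t\setminus\{u_t\}}\max\{x_v,0\}\le s_t. \]
Averaging the $m$ marked rows with tail $u_t$, we obtain
\[ x_{u_{t+1}}\ge x_{u_t}-\inner{\bar a_t,x}-2\eps\ge x_{u_t}-\frac{2R}Ts_t-2\eps. \]
That is, $s_{t+1}\le(1+2R/T)s_t+2\eps$. Since $s_1\le2(d+1)\eps$ and $e^{2R}\le8d^{26}$, it follows that
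\[ s_T\le4d\eps\,e^{2R}\le32/d. \]
So the restriction of $x$ to $V_T$ is within $O(1/d)$ of $e_{u_T}$ in $\ell_1$ norm. Therefore $|c^\top x-\chi|\le1/8$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:mask}}
\begin{proof}
For $K\subseteq V_t$, let $\Pi^K$ be the projector in $\R^K$ onto $\{x|_K:x\in S\}$. Its diagonal entries $\lambda_u$ sum to at most $kq$. Suppose $u\in K$ has $\lambda_u\le\rho^2/2$, and extend the vector
\[ z=\frac{\Pi^Ke_u-\lambda_ue_u}{1-\lambda_u} \]
by zeros. It is supported on $K\setminus\{u\}$, and $\norm z^2=\lambda_u/(1-\lambda_u)\le\rho^2$. Also, $z-e_u=(\Pi^Ke_u-e_u)/(1-\lambda_u)$ lies in $S^\perp$. Hence at most $2kq/\rho^2$ elements $u\in K$ are not covered by $K\setminus\{u\}$.

Now let $K$ contain each element of $V_t$ independently with probability $1/T$. Each exposed $u\in V_t$ is such an uncovered element with probability at least $1/(2T)$. Taking expectations and using \eqref{eq:B}, we get
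\[ |E(S)\cap V_t|\le4kqT/\rho^2\le B/100. \]

Next let $u\notin E(S)$. The support $K$ of the mask is almost surely determined by the row $a\sim\mu_{uv}$. It covers $u$ with probability at least $1-2^{-R}\ge1-d^{-9}$. If it does not, set $\ell(a)=0$ and $\delta(a)=0$. If it does, fix a witness $z$ depending only on $K$, let $\varphi_K$ be the Gaussian density of $a$ given $K$, and set
\[ \delta(a)=z-e_u,\qquad\ell_0(a)=\frac{\varphi_K(a+z)}{\varphi_K(a)},\qquad\ell(a)=\ell_0(a)\,\mathbf 1\{\ell_0(a)\le d\}. \]
Translating by $z$ gives
\[ \int\Phi(a-e_u)\varphi_K(a)\,da=\int\ell_0(a)\Phi(a+\delta(a))\varphi_K(a)\,da, \]
and averaging over $K$ proves \eqref{eq:mask}.

Under the probability density $\ell_0\varphi_K$, the variable $\ln\ell_0$ has law $\mathcal N(s^2/2,s^2)$, where $s^2=\norm z^2/\beta^2\le(\ln d)/100$. It exceeds $\ln d$ with probability at most $d^{-12}$. Thus $\int\ell\,d\mu_{uv}\ge1-d^{-9}-d^{-12}\ge1-d^{-8}$.
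\end{proof}

\subsection{Proof of Lemma~\ref{lem:tilt}}
\begin{proof}
Gaussian hypercontractivity states that a polynomial of degree at most $D$ satisfies $\norm F_{L^4}\le3^{D/2}\norm F_{L^2}$ under the standard Gaussian measure \citep[Chapter~5]{janson}. H\"older's inequality then gives $\norm F_{L^2}\le3^D\norm F_{L^1}$. Let $U=(M-\norm g^2)/\sqrt M$. Under the standard Gaussian measure, $e^{2U}$ has mean
\[ e^{2\sqrt M}(1+4/\sqrt M)^{-M/2}\le e^4. \]
By Cauchy--Schwarz, $\E e^U\le3^De^2$ under the tilted measure. Jensen's inequality now gives \eqref{eq:tiltnorm}.

For \eqref{eq:tiltder}, let $g'$ be an independent standard Gaussian vector. We claim that every scalar polynomial $p$ of degree at most $D$ satisfies
\begin{equation}\label{eq:direction}
\Pr\bigl[|\nabla p(g)[g']|>\lambda|p(g)|\bigr]\le9D^3/\lambda\qquad\text{for all }\lambda>0.
\end{equation}
We may assume that $\kappa=3D/\lambda<1$. Take independent standard Gaussian vectors $h,h'$, and set $h_s=h\cos s+h'\sin s$ and $P(s)=p(h_s)$. For each $s$, the pair $(h_s,\frac{d}{ds}h_s)$ has the same law as $(h,h')$. Hence the probability in \eqref{eq:direction} equals
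\[ \frac{\E_{h,h'}\E_s\bigl[|F(h_s)|\,\mathbf 1\{|P'(s)|>\lambda|P(s)|\}\bigr]}{\E_{h,h'}\E_s|F(h_s)|}, \]
where $s$ is uniform on $[0,2\pi]$.

Fix $h$ and $h'$. Both $F(h_s)$ and $P(s)$ are trigonometric polynomials of degree at most $D$. Bounding each Fourier coefficient gives $\max_s|F(h_s)|\le3D\,\E_s|F(h_s)|$. If $P\equiv0$, the indicator vanishes. Otherwise $e^{iDs}P(s)$ is a polynomial in $e^{is}$ with at most $2D$ roots. Whenever $e^{is}$ is at distance at least $\kappa$ from all of them,
\[ |P'(s)/P(s)|\le D+2D/\kappa\le\lambda. \]
Each root excludes at most a $\kappa/2$ fraction of the circle. So the ratio above is at most $3D\cdot D\kappa$, which proves \eqref{eq:direction}.

Now take further independent standard Gaussian vectors $\zeta$ and $g''$. Apply \eqref{eq:direction} to $p=\inner{\zeta,w}$ in the direction $g''$, and to $\nabla p[g'']$ in the direction $g'$. Except with probability $18D^3/\lambda$,
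\begin{equation}\label{eq:both}
|\inner{\zeta,\nabla w[g'']}|\le\lambda|\inner{\zeta,w}|\qquad\text{and}\qquad|\inner{\zeta,\nabla^2w[g',g'']}|\le\lambda^2|\inner{\zeta,w}|.
\end{equation}
Condition on $g$. A multilinear form in at most three independent Gaussian vectors has fourth moment at most $27$ times its squared second moment. By the Paley--Zygmund inequality, its absolute value is at least half its Frobenius norm with probability at least $1/48$. Also, $|\inner{\zeta,w}|\le10\norm w$ with probability at least $0.99$.

Consequently, if $\norm{\nabla w}_F>20\lambda\norm w$ or $\norm{\nabla^2w}_F>20\lambda^2\norm w$, then \eqref{eq:both} fails with conditional probability at least $1/100$. Such $g$ therefore have probability at most $1800D^3/\lambda$. Taking $\lambda=1800D^3/\alpha$ proves \eqref{eq:tiltder}.
\end{proof}

\end{document}
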